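\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\CC}{\hat{\mathbb{C}}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\Mob}{\mathrm{PSL}_2(\mathbb{C})}
\newcommand{\Haar}{\operatorname{Haar}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\Rat}{\operatorname{Rat}}
\newcommand{\vep}{\varepsilon}

\theoremstyle{plain}
\newtheorem{Main}{Theorem}
\renewcommand{\theMain}{\Alph{Main}}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Def}[Thm]{Definition}

\begin{document}

\title{Collet-Eckmann maps in every M\"obius orbit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the maps $A\circ f$, where $f$ is a fixed rational map of degree at least two and $A$ runs through the M\"obius group. We show that, whatever $f$ is, $A\circ f$ is an ergodic Collet-Eckmann map with Julia set the whole sphere for a set of $A$ of infinite Haar measure. Consequently, the unstable maps have positive Lebesgue measure in every analytic family which is invariant under post-composition. This answers a question of Lyubich for such families. No proper connected subgroup can replace the M\"obius group: in particular, there is a rational map which has an attracting cycle after composition with any rotation.
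\end{abstract}

\section{Introduction}

That chaotic maps can occupy positive measure in a parameter space was discovered by M. Jakobson \cite{J} in the real quadratic family. M. Benedicks and L. Carleson \cite{BC1,BC2} obtained the same conclusion by showing that the derivative along the critical orbit grows exponentially for many parameters. Their method was carried to general families of interval maps by M. Tsujii \cite{T}, and later by B. Gao and W. Shen \cite{GaS}. On the Riemann sphere the basic result is due to M. Rees \cite{R}: the ergodic maps have positive Lebesgue measure in the space $\Rat_d$ of rational maps of degree $d\geq2$. M. Aspenberg \cite{As1} proved that this is also true of the Collet-Eckmann maps, and M. Astorg, T. Gauthier, N. Mihalache and G. Vigny \cite{AGMV} deduced from his construction that the support of the bifurcation measure has positive volume. The closest result to ours is \cite{As2}, where slowly recurrent Collet-Eckmann maps with empty Fatou set are shown to be density points of Collet-Eckmann maps in non-degenerate families through them.

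Less is known about subfamilies of $\Rat_d$. M. Lyubich asked for the Lebesgue measure of the set of $J$-unstable maps in an analytic family of rational maps, and recorded Rees's theorem as the answer for the whole space \cite[Section 3, Problem 6(i)]{BL}. The theorems above apply to a subfamily once one has found in it a starting map whose critical orbits are \emph{all} expanding. If there are more critical values than parameters, it is not clear that such a map exists.

In this paper we treat the families
\[
\MM_f=\{A\circ f: A\in\Mob\},
\]
where $f$ is an arbitrary rational map of degree $d\geq 2$. All members of $\MM_f$ are the same branched covering, with the same critical points. There are three parameters and up to $2d-2$ critical values. For $d=2$ we get all of $\Rat_2$, but for larger $d$ the family need not contain any postcritically finite map. For instance, by Thurston's rigidity theorem \cite{DH}, it contains none if $f$ has at least five critical values and four of them have a transcendental cross-ratio. The corresponding problem on the circle was solved by E. Pujals, L. Robert and M. Shub \cite{PuRS}: every Blaschke product of degree at least two becomes expanding after composition with a rotation from some non-empty open set. On the sphere we have not found in the literature even the statement that $\MM_f$ always contains one map with empty Fatou set.

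Derivatives are measured in the spherical metric, and $V(g)$ denotes the set of critical values of $g$.

\begin{Def}
A rational map $g$ of degree at least two is a \emph{Collet-Eckmann map} (CE) if there are $c,\gamma>0$ such that
\[
|Dg^n(v)|\geq ce^{\gamma n}\quad\text{for all } v\in V(g) \text{ and } n\geq0 .
\]
\end{Def}

This is stronger than the usual definition, since no critical value is exempt. By Marty's criterion all critical values of such a map lie in the Julia set, so there are no attracting or parabolic cycles. There are no Siegel discs or Herman rings either \cite{GS}, and Sullivan's theorem gives $J(g)=\CC$. Moreover, $g$ satisfies the topological Collet-Eckmann condition \cite{PRS}. By \cite[Theorems A--C]{PR} it therefore has an invariant probability measure which is equivalent to Lebesgue measure, ergodic and exponentially mixing.

Let $E_f$ be the set of $A\in\Mob$ such that $A\circ f$ is CE and is $J$-unstable in the family $\MM_f$. This is a Borel set. We write $\|A\|$ for the largest modulus of an entry of a matrix of determinant one representing $A$.

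\begin{Main}\label{thmA}
For every rational map $f$ of degree $d\geq2$, the set $E_f$ has infinite Haar measure. More precisely, there is $c>0$ such that
\[
\Haar\{A\in E_f:\|A\|\leq T\}\geq c\log T
\]
for all large $T$.
\end{Main}

In particular, the critical set of any rational map is also the critical set, with the same multiplicities, of an ergodic rational map. By Fubini's theorem we obtain the following answer to Lyubich's question for a large class of families. We make no claim about families outside this class.

\begin{Main}\label{thmB}
Let $\mathcal A$ be a non-empty complex submanifold of $\Rat_d$, $d\geq2$, which is invariant under post-composition with M\"obius transformations. Then the CE maps which are $J$-unstable in $\mathcal A$ have positive Lebesgue measure in $\mathcal A$.
\end{Main}

In view of \cite{PuRS} one might expect rotations to be enough in Theorem \ref{thmA}. They are not.

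\begin{Main}\label{thmC}
There is a rational map $f$ of degree at least two such that $A\circ f$ has an attracting cycle for every rotation $A$ of the sphere. For every proper connected Lie subgroup $\Gamma$ of $\Mob$ there is a rational map $f$ of degree at least two such that $J(A\circ f)\neq\CC$ for all $A\in\Gamma$.
\end{Main}

To prove Theorem \ref{thmA} we look for the starting map at infinity. Under magnification near a critical point, $\MM_f$ degenerates to the family of maps $M(z^k)$, with $M$ M\"obius. This is a rescaling limit in the sense of \cite{K}. The critical values merge into two clusters, and the limit family contains an explicit postcritically finite map. The perturbations of this map that we need may have larger degree and arbitrarily large derivatives, so the theorems of \cite{R,As1,As2} do not apply to them. Most of the paper is therefore devoted to a version of these theorems which is uniform under singular perturbation (Theorem \ref{singular}).

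The division of orbits into bound and free periods and the large deviation argument are due to Benedicks and Carleson; for rational maps see \cite{As1,As2}. The distortion sums, and the use of parameter discs and essential returns in place of partitions, follow \cite{T,GaS}. The transversality condition is that of \cite{T,Le}. To handle the degeneration, we measure the depth of a return by a radius of univalence instead of by the distance to the critical set.

\section{Some definitions}

Distances are taken in the chordal metric
\[
\sigma(z,w)=\frac{|z-w|}{\sqrt{(1+|z|^2)(1+|w|^2)}}\leq1 ,
\]
and derivatives and areas in the corresponding metric $|dz|/(1+|z|^2)$. Chordal balls are written $B(z,s)$; they have area $\pi s^2$. Discs in the parameter plane are written $\mathbb D(t,s)$, and $|X|$ is the outer Lebesgue measure of $X\subset\C$.

Fix a rational map $h$ of degree at least two and put
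\[
P=\bigcup_{n\geq0}h^n(V(h)),\qquad Z=h^{-1}(V(h)).
\]
We assume that $P$ is finite and disjoint from $Z$. Since $Z$ contains the critical points, none of them is periodic, and all cycles of $h$ are repelling. Fix also a holomorphic vector field $u$ on $\CC$, with flow $\Phi_t\in\Mob$, $t\in\C$. We assume the transversality condition
\begin{equation}\label{transv}
L(v)=\sum_{j=0}^\infty (Dh^j(v))^{-1}u(h^j(v))\neq0\quad\text{for all }v\in V(h).
\end{equation}
Finally, fix an integer $d\geq\deg h$.

\begin{Def}
Let $\GG(\vep)$ be the set of rational maps $G$ of degree at most $d$ such that
\begin{itemize}
\item[i)] $\sigma(G(z),h(z))\leq\vep$ whenever $\sigma(z,Z)\geq\vep$,
\item[ii)] the Hausdorff distance between $V(G)$ and $V(h)$ is at most $\vep$.
\end{itemize}
For $G\in\GG(\vep)$ we put $g_t=\Phi_t\circ G$.
\end{Def}

\begin{Thm}\label{singular}
Let $\kappa>0$. For every sufficiently small $\rho>0$ there is $\vep>0$ with the following property. If $G\in\GG(\vep)$, then for all $t\in\mathbb D(0,\rho)$ outside a set of measure at most $\kappa\rho^2$, the map $g_t$ is CE and is $J$-unstable in the family $(g_t)$.
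\end{Thm}

The letters $C$ and $c$ denote positive constants which depend only on $h$, $u$ and $d$, and which may change from line to line. We then choose, \emph{in this order}, a large integer $\Delta$, a large integer $N$, a small $\rho$ and a small $\vep$. Each may depend on $\kappa$ and on the earlier ones, and all lemmas are understood under this convention. Put $\delta=e^{-\Delta}$. Constants which also depend on $\delta$ are written $C_\delta$ and $c_\delta$. We always take $G\in\GG(\vep)$ and $|t|\leq\rho$, we assume that $\Phi_t$ and its inverse are $2$-Lipschitz, and we often write $g=g_t$.

\subsection{The radius of univalence}
Put
\[
\ell(z)=\sigma(G(z),V(G)),\qquad \omega(z)=\frac{\ell(z)}{|DG(z)|},
\]
with $\omega(z)=0$ at the critical points of $G$. These functions do not depend on $t$. Let $\omega_h$ be the same function for $h$. It is comparable to $\sigma(\cdot,Z)$. As $\vep,\rho\to0$, we have $g\to h$, $|Dg|\to|Dh|$ and $\omega\to\omega_h$ uniformly on compact subsets of $\CC\setminus Z$.

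For an orbit of $g$ we write
\[
D_n(z)=|Dg^n(z)|,\qquad S_n(z)=\sum_{j=0}^{n-1}\frac{D_j(z)}{\omega(g^j(z))},
\]
where $S_n(z)=\infty$ if one of the denominators vanishes. We have
\begin{equation}\label{cocycle}
S_{m+n}(z)=S_m(z)+D_m(z)S_n(g^m(z)),
\end{equation}
and, since $|Dg|\leq2/\omega$,
\begin{equation}\label{DS}
D_j(z)\leq2S_n(z)\quad\text{for }1\leq j\leq n.
\end{equation}

\subsection{Bound and free periods}
For $v\in V(G)$ put
\[
\xi_n=\xi_{n,v}(t)=g_t^n(\Phi_t(v)).
\]
These are the orbits of the critical values of $g_t$. When no point is indicated, $D_n$ and $S_n$ are evaluated at $\xi_0$. Let
\[
U=\{z:\omega(z)<\delta\}.
\]
A time $\nu$ with $\xi_\nu\in U$ is a \emph{return}, and $r=-\log\omega(\xi_\nu)\in(\Delta,\infty]$ is its \emph{depth}.

\begin{Def}
Let $\nu$ be a return of finite depth. Choose $\hat v\in V(G)$ closest to $G(\xi_\nu)$, and let $\hat\xi_j,\hat D_j,\hat S_j$ refer to the orbit $\xi_{j,\hat v}(t)$. The length of the \emph{bound period} is
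\[
p=\sup\{j\geq0: 2\ell(\xi_\nu)\hat S_j\leq\theta\},
\]
where $\theta$ is the constant of Lemma \ref{shadow}. If the depth is infinite we put $p=\infty$.
\end{Def}

The \emph{free returns} $\nu_1<\nu_2<\cdots$ are defined as follows. The first return is $\nu_1$. If $\nu_i$ has depth $r_i$ and bound period $p_i$, then $\nu_{i+1}$ is the first return with $\nu_{i+1}\geq\nu_i+p_i+1$. The \emph{total depth} up to time $n$ is
\[
R_n=R_n(t,v)=\sum_{\nu_i\leq n}r_i .
\]

\section{Distortion}

We have no control of $G$ near $Z$, except for the bound on its degree. The next two lemmas show that this is enough.

\begin{Lem}\label{cover}
For all $w\in\CC$ and $s>0$, the set $G^{-1}(B(w,s))$ is covered by at most $d$ balls of radius $Cs^{1/d}$.
\end{Lem}

\begin{proof}
After composing $G$ and $h$ with a rotation we may assume that $w=0$. Write $G=F_1/F_2$ with homogeneous polynomials of degree $m\leq d$, normalised so that the maximum of $|F_1|^2+|F_2|^2$ on the unit sphere of $\C^2$ is $1$. On that sphere,
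\[
|F_1|=a_1\prod_{i=1}^m\sigma(z,x_i),\qquad |F_2|=a_2\prod_{i=1}^m\sigma(z,y_i),
\]
where $x_i$ and $y_i$ are the zeros and poles of $G$, and $a_1^2+a_2^2\geq1$. Since $|F_1|\leq\sigma(G(z),0)$, it suffices to prove that $a_1\geq c$.

Suppose that $a_1<1/2$, so that $a_2>1/2$. If $s_0>0$ is a small constant, which can be taken independent of $w$, the set
\[
\{z:\sigma(h(z),0)\geq2s_0,\ \sigma(z,Z)\geq s_0\}
\]
has area larger than $\pi ds_0^2$. So it contains a point $z$ at distance at least $s_0$ from every $y_i$. For $\vep\leq s_0$ we get
\[
s_0\leq\sigma(G(z),0)\leq|F_1|/|F_2|\leq2a_1s_0^{-d}. \qedhere
\]
\end{proof}

\begin{Lem}\label{local}
There is a constant $\theta_0>0$ such that the following holds.
\begin{itemize}
\item[i)] $\omega(z)\leq C\ell(z)^{1/d}$ for all $z$.
\item[ii)] $\Area\{\omega\leq s\}\leq Cs$ for all $s>0$.
\item[iii)] If $\omega(z)>0$ and $0<x=\sigma(z,z')/\omega(z)\leq\theta_0$, then the ratios
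\[
\frac{\sigma(g(z),g(z'))}{|Dg(z)|\,\sigma(z,z')},\qquad\frac{|Dg(z')|}{|Dg(z)|},\qquad\frac{\omega(z')}{\omega(z)}
\]
lie in $[e^{-Cx},e^{Cx}]\subset[1/2,2]$.
\end{itemize}
\end{Lem}

\begin{proof}
Let $\ell=\ell(z)>0$ and $\omega=\omega(z)$. The map $G$ has an inverse branch $\varphi$ on $B(G(z),\ell)$ which sends $G(z)$ to $z$. Choose coordinates, by rotations of the source and of the target, in which $z=G(z)=0$. Let $\tau>0$ be a small constant. The image under $\varphi$ of the disc $|w|<\tau\ell$ is connected. By Lemma \ref{cover}, $\varphi$ is therefore bounded on this disc by $C(\tau\ell)^{1/d}\leq1$. Since $|\varphi'(0)|=\omega/\ell$, Schwarz's lemma gives i).

By Koebe's theorems the image contains the disc of radius $\tau\omega/4$. If $\theta_0$ is small, they also give
\[
|G(z')|=|G'(0)||z'|e^{O(x)},\qquad|G'(z')|=|G'(0)|e^{O(x)} .
\]
Here $|z'|\leq Cx$ by i), and $|G(z')|\leq Cx\ell$. Hence Euclidean and spherical quantities agree up to a factor $e^{O(x)}$, and $\ell(z')=\ell e^{O(x)}$. Composition with $\Phi_t$ contributes another factor $e^{O(x)}$. This proves iii).

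If $G(z)=w$ and $0<\omega(z)\leq s$, then i) gives
\[
|DG(z)|^{-2}=\frac{\omega(z)^2}{\sigma(w,V(G))^2}\leq Cs\,\sigma(w,V(G))^{-2+1/d}.
\]
Each $w$ has at most $d$ preimages, and $V(G)$ has at most $2d-2$ points. Integration over $w$ gives ii).
\end{proof}

\begin{Lem}[Distortion along orbits]\label{shadow}
There is a constant $\theta>0$ with the following property. Let $n\geq1$, $z,z'\in\CC$ and $t'\in\C$. Put $z_j=g_t^j(z)$ and $z_j'=g_{t'}^j(z')$. Suppose that $S_n(z)<\infty$ and $YS_n(z)\leq\theta$, where
\[
Y=\sigma(z,z')+\|u\|_\infty|t-t'|\sum_{j=1}^n\frac1{D_j(z)} .
\]
Then $\sigma(z_j,z_j')\leq2YD_j(z)$ for $j\leq n$, and $\omega(z'_j)/\omega(z_j)\in[1/2,2]$ for $j<n$. If $t'=t$, then also $D_j(z')/D_j(z)\in[1/2,2]$ for $j\leq n$.
\end{Lem}

\begin{proof}
Put $y_j=\sigma(z_j,z'_j)/D_j(z)$ and $x_j=\sigma(z_j,z_j')/\omega(z_j)$. The maps $g_t$ and $g_{t'}$ are at uniform distance at most $\|u\|_\infty|t-t'|$. So, as long as $x_j\leq\theta_0$, Lemma \ref{local} gives
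\[
y_{j+1}\leq e^{Cx_j}y_j+\|u\|_\infty|t-t'|/D_{j+1}(z).
\]
If $j<n$ and $y_i\leq2Y$ for all $i\leq j$, then $\sum_{i\leq j}x_i\leq2YS_n(z)\leq2\theta$. For small $\theta$ this gives $y_{j+1}\leq e^{2C\theta}Y\leq2Y$. The first claim follows by induction. The other two follow from Lemma \ref{local} and $\sum_{i<n}x_i\leq2\theta$.
\end{proof}

\section{Expansion during the free period}

We first locate the set $U$.

\begin{Lem}\label{where}
We have $\sigma(z,Z)\leq C\delta$ for $z\in U$, and $\sigma(z,Z)\geq c\delta$ for $z\notin U$.
\end{Lem}

\begin{proof}
If $C$ is large, then $\omega_h\geq2\delta$ on $\{\sigma(\cdot,Z)\geq C\delta\}$. Hence $\omega\geq\delta$ there, which is the first claim. Similarly, there is a constant $c'<\theta_0/2$ such that $\omega<\delta/2$ on the circles of radius $c'\delta$ about the points of $Z$. If $z\notin U$, then $\omega\geq\delta/2$ on $B(z,\theta_0\delta)$ by Lemma \ref{local}. This ball therefore contains none of the circles, and $\sigma(z,Z)\geq\theta_0\delta/2$.
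\end{proof}

Let $W$ be the $b$-neighbourhood of $P$, where $b>0$ is a small constant with $\sigma(P,Z)\geq4b$. By Lemma \ref{where} we may assume that $U$ lies within distance $b$ of $Z$.

The map $h$ expands its orbifold metric by a definite factor \cite[\S19]{Mi}. The density of this metric is bounded below, and it is bounded above outside $W$. Also, $P$ contains no critical point and its cycles are repelling. So, if $b$ is small, there is $\lambda_0>1$ such that
\begin{equation}\label{hexp}
|Dh^n(z)|\geq c\lambda_0^n\quad\text{if } h^n(z)\notin W,\text{ or if } z,\dots,h^{n-1}(z)\in W.
\end{equation}
Fix $1<\lambda<\lambda_0$, and put $\gamma=\frac12\log\lambda$.

\begin{Lem}\label{free}
Suppose that $g^j(z)\notin U$ for $0\leq j<n$. Then $D_n(z)\geq c_\delta\lambda^n$. If moreover $g^n(z)\in U$, then
\[
D_n(z)\geq c\lambda^n\qquad\text{and}\qquad S_n(z)\leq C\Delta D_n(z).
\]
\end{Lem}

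\begin{proof}
Consider first an orbit $z_j=h^j(z)$ with $\sigma(z_j,Z)\geq c\delta$ for $j<n$. Cut it at the last $j<n$ with $z_j\notin W$, if there is one. At that point $|Dh(z_j)|\geq c_\delta$, and (\ref{hexp}) applies before and after it. Thus
\begin{equation}\label{hfree}
|Dh^n(z)|\geq c_\delta\lambda_0^n .
\end{equation}

Suppose in addition that $z_n\notin W$. The ball $B(z_n,b)$ misses $P$, so it pulls back univalently along the orbit. For $j<n$ the pull-back containing $z_j$ misses $Z$, because $h^{n-j}(Z)\subset P$. Send the point of $Z$ closest to $z_j$ to $0$, and another point of $Z$ to $\infty$. Koebe's one-quarter theorem then gives $|Dh^{n-j}(z_j)|^{-1}\leq C\sigma(z_j,Z)$. Together with (\ref{hexp}) this yields
\begin{equation}\label{hsum}
\sum_{j<n}\frac1{\omega_h(z_j)|Dh^{n-j}(z_j)|}\leq C\sum_{m\geq1}\min\{1,\delta^{-1}\lambda_0^{-m}\}\leq C\Delta .
\end{equation}

Now choose $m_0=m_0(\delta)$ such that $\lambda^{-m_0}\leq\delta$ and $c_\delta\lambda_0^{m_0}\geq2\lambda^{m_0}$, with $c_\delta$ from (\ref{hfree}). By Lemma \ref{where}, an orbit segment of $g$ of length at most $m_0$ which avoids $U$ is as close as we wish to a segment of $h$ of the above kind, provided that $\rho$ and $\vep$ are small. So the lemma holds for $n\leq m_0$, and segments of length $m_0$ have derivative at least $\lambda^{m_0}$.

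For general $n$, cut the orbit into segments of length $m_0$ followed by a shorter one. This gives both lower bounds. In $S_n(z)/D_n(z)$ the last $m_0$ terms contribute at most $C\Delta$, and the others at most $C\delta^{-1}\sum_{m>m_0}\lambda^{-m}\leq C$.
\end{proof}

The first $N$ iterates of a critical value of $g$ follow an orbit of $h$ in $P$ as closely as we wish. Therefore there is a constant $0<c_1\leq1$, independent of $\Delta$ and $N$, such that
\begin{equation}\label{start}
\xi_n\notin U,\qquad D_n\geq c_1\lambda^n,\qquad S_{n+1}\leq c_1^{-1}D_n\qquad\text{for }0\leq n\leq N .
\end{equation}

\section{Expansion during the bound period}

Put $K=2d/\gamma$ and $\alpha=1/(40K)$. Let $\beta>0$ be a small constant, to be fixed in Lemma \ref{BE}. It depends only on $h$, $u$ and $d$.

\begin{Def}
A parameter $t$ satisfies $(\mathcal B_n)$ if $R_m(t,v)\leq\beta m$ for all $m\leq n$ and all $v\in V(G)$. It satisfies $(\mathcal E_n)$ if
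\[
D_m\geq c_1e^{\gamma m}\qquad\text{and}\qquad S_m\leq c_1^{-1}e^{\alpha m}D_{m-1}
\]
for all $1\leq m\leq n$ and all $v\in V(G)$.
\end{Def}

By (\ref{start}), every $t$ with $|t|\leq\rho$ satisfies $(\mathcal B_N)$ and $(\mathcal E_N)$.

\begin{Lem}\label{bound}
Suppose that $t$ satisfies $(\mathcal E_n)$, and let $\nu$ be a return of depth $r\leq n/K$. Then its bound period satisfies $p+1\leq Kr$, and
\begin{itemize}
\item[i)] $\omega(\xi_{\nu+j})\geq e^{-(d+1)r}$ for $0\leq j\leq p$,
\item[ii)] $e^{-dr}\leq D_j(\xi_\nu)\leq e^{2r}$ for $0\leq j\leq p+1$,
\item[iii)] $D_{p+1}(\xi_\nu)\geq ce^{39r/40}$ and $S_{p+1}(\xi_\nu)\leq Ce^{r/40}D_{p+1}(\xi_\nu)$.
\end{itemize}
\end{Lem}

\begin{proof}
Put $\ell=\ell(\xi_\nu)$. By Lemma \ref{local} and the definition of $\omega$,
\begin{equation}\label{firststep}
ce^{-dr}\leq\ell\leq1,\qquad\tfrac12\ell e^r\leq|Dg(\xi_\nu)|\leq2\ell e^r .
\end{equation}
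By $(\mathcal E_n)$, (\ref{DS}) and the definition of $p$,
\begin{equation}\label{Dhat}
c_1e^{\gamma j}\leq\hat D_j\leq C/\ell\qquad\text{for }0\leq j\leq\min(p,n).
\end{equation}
Every such $j$ satisfies $j+1\leq(dr+C)/\gamma\leq Kr\leq n$, because $r>\Delta$. It follows that $p<n$ and $p+1\leq Kr$.

We have $\sigma(\xi_{\nu+1},\hat\xi_0)\leq2\ell$. By Lemma \ref{shadow}, $D_j(\xi_{\nu+1})$ is within a factor $2$ of $\hat D_j$ for $j\leq p$, and $\omega(\xi_{\nu+1+j})$ is within a factor $2$ of $\omega(\hat\xi_j)$ for $j<p$. Now ii) follows from (\ref{firststep}) and (\ref{Dhat}). For $j<p$ we have $\omega(\hat\xi_j)\geq\hat D_j/\hat S_p\geq c\ell$, which gives i).

The maximality of $p$ and $(\mathcal E_n)$ give
\[
\frac\theta{2\ell}<\hat S_{p+1}\leq c_1^{-1}e^{\alpha(p+1)}\hat D_p\leq c_1^{-1}e^{r/40}\hat D_p .
\]
Hence $D_{p+1}(\xi_\nu)\geq\frac14\ell e^r\hat D_p\geq ce^{39r/40}$. By (\ref{cocycle}),
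\[
S_{p+1}(\xi_\nu)\leq e^r+4|Dg(\xi_\nu)|\hat S_p\leq Ce^{r/40}D_{p+1}(\xi_\nu). \qedhere
\]
\end{proof}

A small total depth now implies exponential growth.

\begin{Lem}\label{BE}
If the constant $\beta$ is small enough, then $(\mathcal B_{n-1})$ implies $(\mathcal E_n)$.
\end{Lem}

\begin{proof}
We use induction on $n$. We may assume that $n>N$ and that $(\mathcal E_{n-1})$ holds. Fix $v$, and put $R=R_{n-1}(t,v)\leq\beta(n-1)$. If $\beta\leq1/K$, Lemma \ref{bound} applies to every free return $\nu_i\leq n-1$.

Let $0\leq j\leq m\leq n$. Cut $[j,m]$ at the end points of the intervals $[\nu_i,\nu_i+p_i+1]$, $\nu_i\leq n-1$. Along a piece of length $l$ inside such an interval the derivative is at least $e^{-(d+2)r_i}\geq\lambda^le^{-Cr_i}$, since $l\leq Kr_i$. The remaining pieces avoid $U$, and all but possibly the last one end at some $\nu_i$. By Lemma \ref{free} such a piece contributes at least $c\lambda^l\geq e^{-r_i}\lambda^l$, and the last one at least $c_\delta\lambda^l$. Thus
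\[
D_m/D_j\geq c_\delta e^{-CR}\lambda^{m-j}.
\]
Also $\omega(\xi_j)\geq\delta e^{-(d+1)R}$ for $j<n$. So there is a constant $C_2$ such that
\[
D_n\geq c_\delta e^{(2\gamma-C_2\beta)n},\qquad S_n\leq C_\delta e^{C_2\beta n}D_{n-1}.
\]
Take $\beta\leq1/K$ with $C_2\beta\leq\frac12\min(\alpha,\gamma)$. Since $n>N$ and $N$ is chosen after $\delta$, we obtain $(\mathcal E_n)$.
\end{proof}

For a free return $\nu_i$ put
\[
q_i=\max\{0,\log(S_{\nu_i}/D_{\nu_i})\}.
\]
This number measures how far the orbit is from the large scale just before the return.

\begin{Lem}\label{deficit}
We have $q_1\leq\Delta/20$. If $t$ satisfies $(\mathcal B_{n-1})$ and $\nu_{i+1}\leq n$, then
\[
q_{i+1}\leq\max\{q_i-r_i/2,\ r_i/20\}+1 .
\]
\end{Lem}

\begin{proof}
The first claim follows from Lemma \ref{free}, since $C\Delta\leq e^{\Delta/20}$. For the second, put $m=\nu_{i+1}-\nu_i$ and $z=\xi_{\nu_i}$. By Lemma \ref{BE}, Lemma \ref{bound} applies to $\nu_i$. Combining it with Lemma \ref{free} and (\ref{cocycle}), we get
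\[
D_m(z)\geq ce^{39r_i/40}\geq e^{r_i/2},\qquad\frac{S_m(z)}{D_m(z)}\leq Ce^{r_i/40}+C\Delta\leq e^{r_i/20}.
\]
Using (\ref{cocycle}) once more, $S_{\nu_{i+1}}/D_{\nu_{i+1}}\leq e^{q_i-r_i/2}+e^{r_i/20}$.
\end{proof}

\section{Parameter-phase distortion}

Here the transversality condition is used. We write $\xi_n'$ for the derivative with respect to $t$.

\begin{Lem}\label{paramder}
If $n\geq N$ and $t$ satisfies $(\mathcal E_n)$, then $|\xi_n'(t)|\geq cD_n$.
\end{Lem}

\begin{proof}
Differentiating $\xi_0=\Phi_t(v)$ and $\xi_{j+1}=\Phi_t(G(\xi_j))$, we find
\[
(Dg^n(\xi_0))^{-1}\xi_n'(t)=\sum_{j=0}^n(Dg^j(\xi_0))^{-1}u(\xi_j).
\]
The terms with $j>N$ contribute at most $Ce^{-\gamma N}$, and the same holds for the series (\ref{transv}). For small $\rho$ and $\vep$, the terms with $j\leq N$ are as close as we wish to those of $L(v_*)$, where $v_*\in V(h)$ is closest to $v$. Hence the sum has norm at least $\frac12\min_{v_*}|L(v_*)|$.
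\end{proof}

\begin{Lem}\label{discs}
There is a constant $\theta_1>0$ with the following property. Let $n\geq N$, let $t$ satisfy $(\mathcal E_n)$, fix $v$, and put $\rho_n(t)=\theta_1/S_n$.
\begin{itemize}
\item[i)] On $\mathbb D(t,5\rho_n(t))$ the map $\xi_n$ is injective, and $|\xi_n'|\geq cD_n$, where $D_n$ is taken at the centre $t$.
\item[ii)] If $|t'-t|<\rho_n(t)$, then $\omega(\xi_j(t'))\leq2\omega(\xi_j(t))$ for all $j<n$.
\item[iii)] If $\xi_n(t)\in U$, then $\rho_n(t)\leq\rho$.
\end{itemize}
\end{Lem}

\begin{proof}
Apply Lemma \ref{shadow} to $z=\Phi_t(v)$ and $z'=\Phi_{t'}(v)$. By $(\mathcal E_n)$ we have $Y\leq C|t-t'|$. So if $\theta_2$ is a small constant and $|t'-t|<\theta_2/S_n$, then the conclusion of ii) holds, and by (\ref{DS})
\begin{equation}\label{move}
\sigma(\xi_n(t'),\xi_n(t))\leq C\theta_2D_n/S_n<b .
\end{equation}
Rotate the sphere so that $\xi_n(t)=0$. Then $\xi_n$ is a holomorphic function on $\mathbb D(t,\theta_2/S_n)$, bounded by $C\theta_2D_n/S_n$, and $|\xi_n'(t)|\geq cD_n$ by Lemma \ref{paramder}. If $\theta_1/\theta_2$ is a small enough constant, Cauchy's estimates give $|\xi_n'(t')-\xi_n'(t)|\leq\frac12|\xi_n'(t)|$ on $\mathbb D(t,5\theta_1/S_n)$. This proves i) and ii).

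By (\ref{DS}) and $(\mathcal E_n)$ we have $\rho_n(t)\leq Ce^{-\gamma n}$. So iii) holds when $n$ exceeds some $N_1=N_1(\rho)$. Since $\vep$ is chosen after $\rho$, we may assume that $\xi_j(0)\in W$ for $j\leq N_1$. If $n\leq N_1$ and $\rho_n(t)>\rho$, then (\ref{move}) applies to $t'=0$. But $W$ and $U$ are at distance at least $2b$, so $\xi_n(t)\notin U$.
\end{proof}

\section{Large deviations}

For $n>N$ and $v\in V(G)$, let $X_{n,v}$ be the set of $t\in\mathbb D(0,\rho)$ which satisfy $(\mathcal B_{n-1})$ but have $R_n(t,v)>\beta n$. For such $t$, the condition $(\mathcal E_n)$ holds by Lemma \ref{BE}, and $n$ is a free return of the orbit of $v$, say $n=\nu_I$. We call $\nu_i$ \emph{essential} if $q_i\leq r_i/4$, and \emph{inessential} otherwise.

\begin{Lem}\label{essential}
For $t\in X_{n,v}$, the depths of the essential returns $\nu_i\leq n$ add up to at least $\beta n/2$.
\end{Lem}

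\begin{proof}
If $r_I=\infty$, then $\nu_I$ is essential and we are done. So let all depths be finite, and recall that they exceed $\Delta\geq30$. For $i<I$, Lemma \ref{deficit} gives
\[
q_{i+1}\leq r_i/6\ \text{ if $\nu_i$ is essential},\qquad q_{i+1}\leq q_i-r_i/6\ \text{ otherwise}.
\]
For the purpose of this proof, define $q_{I+1}$ by equality in the relevant formula. Then $q_{I+1}\geq0$. The first return is essential, so summation gives
\[
0\leq6q_{I+1}\leq\sum_{\nu_i\text{ essential}}r_i-\sum_{\nu_i\text{ inessential}}r_i .
\]
The two sums add up to $R_n>\beta n$.
\end{proof}

\begin{Lem}\label{ld}
We have $|X_{n,v}|\leq4\pi\rho^2e^{-\beta n/48}$.
\end{Lem}

\begin{proof}
To each $t\in X_{n,v}$ we associate a \emph{history}. It consists of the essential returns $N<m_1<\dots<m_s\leq n$ and the integer parts $k_1,\dots,k_s\geq\Delta$ of their depths. If the last depth is infinite, we let $k_s$ be any integer larger than $\Delta$, $\beta n$ and $4q_I$. By Lemma \ref{essential} and the definitions,
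\begin{equation}\label{history}
\sum_lk_l\geq\beta n/4,\qquad\omega(\xi_{m_l}(t))\leq e^{-k_l},\qquad S_{m_l}/D_{m_l}\leq e^{(k_l+1)/4}.
\end{equation}

Fix a history, and let $X$ be the set of parameters to which it is associated. Put
\[
\Omega_l=\bigcup_{t\in X}\mathbb D(t,\rho_{m_l}(t))\quad(1\leq l\leq s),\qquad\Omega_{s+1}=X .
\]
Since $S_m$ increases with $m$, these sets are nested. By Lemma \ref{discs} iii), $\Omega_1\subset\mathbb D(0,2\rho)$. By Lemma \ref{discs} ii) and (\ref{history}),
\[
\omega(\xi_{m_l}(t'))\leq2e^{-k_l}\quad\text{for all }t'\in\Omega_{l+1}.
\]

By Vitali's covering lemma, there is a disjoint subfamily of the discs forming $\Omega_l$ whose five-fold enlargements cover $\Omega_l$. Let $\mathbb D(t,\rho_{m_l}(t))$ be one of them. Lemma \ref{discs} i), Lemma \ref{local} ii) and (\ref{history}) give
\[
|\Omega_{l+1}\cap\mathbb D(t,5\rho_{m_l}(t))|\leq\frac{Ce^{-k_l}}{D_{m_l}^2}\leq Ce^{-k_l/2}\rho_{m_l}(t)^2 .
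\]
We sum over the subfamily and use $k_l\geq\Delta$ to absorb the constant. This gives $|\Omega_{l+1}|\leq e^{-k_l/3}|\Omega_l|$, and therefore
\[
|X|\leq4\pi\rho^2\prod_le^{-k_l/3}\leq4\pi\rho^2e^{-\beta n/24}\prod_le^{-k_l/6}.
\]
The sum of the last product over all histories is at most
\[
\Bigl(1+\sum_{k\geq\Delta}e^{-k/6}\Bigr)^n\leq e^{\beta n/48},
\]
because $\Delta$ is chosen after $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{singular}]
By Lemma \ref{ld}, the union of the sets $X_{n,v}$ has measure at most
\[
(2d-2)\,4\pi\rho^2\sum_{n>N}e^{-\beta n/48}\leq\kappa\rho^2
\]
if $N$ is large. Any other $t\in\mathbb D(0,\rho)$ satisfies $(\mathcal B_n)$ for all $n$. By Lemma \ref{BE} it satisfies $(\mathcal E_n)$ for all $n$, so $g_t$ is CE. By Lemma \ref{paramder} we have $|\xi_n'(t)|\to\infty$, so the functions $\xi_n$ do not form a normal family near $t$. A family with marked critical points is $J$-stable at a parameter exactly when all critical orbits are normal there (\cite{MSS}, \cite[Theorem 4.2]{Mc}). Hence $g_t$ is $J$-unstable.
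\end{proof}

\section{Conclusion and proofs of the main theorems}

\subsection{The starting map}
For $k\geq2$ put $\zeta=e^{i\pi/k}$ and
\[
M_0(w)=\frac{w+\zeta}{1+\zeta w},\qquad h(z)=M_0(z^k),\qquad u=(1-z^2)\frac\partial{\partial z}.
\]
Since $\zeta^2\neq1$, the map $M_0$ is a M\"obius transformation, and it fixes $1$ and $-1$. The critical values of $h$ are $\zeta$ and $\zeta^{-1}$, and $Z=\{0,\infty\}$. We have
\[
h(\zeta^{\pm1})=-1,\qquad h(-1)=(-1)^k,\qquad h(1)=1 .
\]
So $P\subset\{\zeta,\zeta^{-1},1,-1\}$ is finite and disjoint from $Z$. The field $u$ vanishes at $\pm1$, and therefore $L(\zeta^{\pm1})=u(\zeta^{\pm1})\neq0$. Thus Theorem \ref{singular} applies to $h$ and $u$.

\subsection{Proof of Theorem \ref{thmA}}
If $M_1,M_2\in\Mob$, then $A\circ M_1\circ f\circ M_2$ is conjugate to $(M_2AM_1)\circ f$. Haar measure on $\Mob$ is bi-invariant, and $\|M_2AM_1\|$ is comparable to $\|A\|$. So we may assume that
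\[
f(z)=z^k(1+O(z))\quad\text{as }z\to0,
\]
for some $k\geq2$. For $\eta>0$ put $H_\eta(z)=\eta z$ and
\[
f_\eta(z)=\eta^{-k}f(\eta z).
\]
As $\eta\to0$, we have $f_\eta\to z^k$ uniformly on compact subsets of $\C$. The set $V(f)$ contains $0$ and at least one other point. Hence $V(f_\eta)=\eta^{-k}V(f)$ tends to $\{0,\infty\}$ in the Hausdorff metric.

Take $\rho$ and $\vep$ from Theorem \ref{singular}, with $\kappa=1$ and $d=\deg f$. There are a compact neighbourhood $\mathcal N$ of $M_0$ and $\eta_0>0$ such that
\[
M\circ f_\eta\in\GG(\vep)\quad\text{for all }M\in\mathcal N\text{ and }0<\eta\leq\eta_0 .
\]
Put $\mathcal K=\{\Phi_tM:|t|\leq\rho,\ M\in\mathcal N\}$. Taking $\rho$ and $\mathcal N$ small, we may assume that the lower left entry of the matrices in $\mathcal K$ is bounded away from zero.

Let $M\in\mathcal N$ and $\eta\leq\eta_0$. By Theorem \ref{singular}, the set of $t\in\mathbb D(0,\rho)$ with $\Phi_tM\in E_{f_\eta}$ has measure at least $(\pi-1)\rho^2$. Here we use that instability along a curve implies instability in the whole family. By left invariance and Fubini's theorem,
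\begin{align*}
\pi\rho^2\Haar(E_{f_\eta}\cap\mathcal K)&\geq\int_{\mathbb D(0,\rho)}\Haar\{M\in\mathcal N:\Phi_tM\in E_{f_\eta}\}\,dt\\
&\geq(\pi-1)\rho^2\Haar(\mathcal N).
\end{align*}
So $\Haar(E_{f_\eta}\cap\mathcal K)$ is bounded below independently of $\eta$.

The map $H_\eta$ conjugates $M\circ f_\eta$ to $A\circ f$, where $A=H_\eta MH_\eta^{-k}$. The correspondence $M\mapsto A$ preserves Haar measure and sends $E_{f_\eta}$ onto $E_f$. For $M\in\mathcal K$ the largest entry of $A$ is the lower left one when $\eta$ is small, so $\|A\|$ is comparable to $\eta^{-(k+1)/2}$. Let $\eta$ run through a geometric sequence with small ratio. The sets $H_\eta\mathcal KH_\eta^{-k}$ are then pairwise disjoint, and the number of them contained in $\{\|A\|\leq T\}$ is at least a constant times $\log T$. Each meets $E_f$ in a set of measure bounded below. \qed

\begin{Rem}
The exclusion argument used only the single complex parameter $t$. Thus every $\MM_f$ contains holomorphic curves in which the ergodic and $J$-unstable maps have positive area, however many critical values $f$ has.
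\end{Rem}

\subsection{Proof of Theorem \ref{thmB}}
Let $X$ be the Borel set of CE maps which are $J$-unstable in $\mathcal A$, and suppose that it is a null set. Each $A\in\Mob$ acts on $\mathcal A$ as a diffeomorphism, so $\{f\in\mathcal A:A\circ f\in X\}$ is null for every $A$. By Fubini's theorem there is $f\in\mathcal A$ such that $\{A:A\circ f\in X\}$ has Haar measure zero. This set contains $E_f$, which contradicts Theorem \ref{thmA}. \qed

\subsection{Proof of Theorem \ref{thmC}}
For $0<\mu\leq1$ define, off the unit circle,
\[
\psi_\mu(z)=\begin{cases}\mu z,&|z|<1,\\-z/\mu,&|z|>1.\end{cases}
\]
A direct computation shows that $|D\psi_\mu|<1$ at every point of its domain if $\mu<1$.

We claim that for every rotation
\[
A(z)=\frac{az+b}{-\bar bz+\bar a},\qquad|a|^2+|b|^2=1,
\]
the map $A\circ\psi_1$ has a cycle of period at most two, off the unit circle, with multiplier different from $1$. There are three cases.

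If $\operatorname{Im}a\neq0$, then $A$ has two antipodal fixed points, with multipliers different from $1$. A fixed point $z$ on the unit circle would satisfy $a-\bar a=-2\operatorname{Re}(\bar bz)$, which is impossible. So one of the fixed points lies in $|z|<1$.

If $\operatorname{Re}a\neq0$, apply the same argument to the rotation $A(-z)$, whose coefficients are $ia$ and $-ib$. It has a fixed point in $|z|>1$.

If $a=0$, then $\{0,\infty\}$ is a cycle of $A\circ\psi_1$ with multiplier $-1$. This proves the claim.

By the implicit function theorem and the compactness of the rotation group, there are $\mu<1$ and a compact set $\Lambda$ off the unit circle such that every $A\circ\psi_\mu$ has a cycle in $\Lambda$. Choose $s>0$ and $\tau<1$ such that the closed $s$-neighbourhood of $\Lambda$ misses the unit circle and $|D\psi_\mu|\leq\tau$ on it. Here we use the geodesic distance. On this neighbourhood the rational maps
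\[
f_n(z)=z\,\frac{\mu-\mu^{-1}z^n}{1+z^n}
\]
converge uniformly to $\psi_\mu$. So for one large $n$ and every rotation $A$, the map $A\circ f_n$ sends the ball of radius $s$ about each point of the cycle compactly into the ball of radius $s$ about the next point. By Schwarz's lemma it has an attracting cycle.

Finally, a proper connected Lie subgroup of $\Mob$ is conjugate to a subgroup of the rotation group, of the affine group, or of the automorphism group of the unit disc. The first case has just been treated. In the other two cases take $f(z)=z^2$. Then $A\circ f$ is a polynomial or a Blaschke product, and its Fatou set is not empty. \qed

\end{document}
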